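\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sn}{Sn}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}

\begin{document}

\title{On Hensel's lemma for the norm principle in arbitrary index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discretely valued field whose residue field $k$ has characteristic different from $2$. Soofiani asked whether the norm principle for the spinor groups of all central simple algebras with orthogonal involution lifts from the finite extensions of $k$ to $K$. We show that it does not: for a suitable complex surface $S$ and $k=\mathbb{C}(S)((t))$, lifting fails for an algebra of degree $8$ and index $4$. We also prove the norm principle over $K$, in every degree and index, when $k$ is a number field or has cohomological $2$-dimension at most $2$. Both the degree and the cohomological dimension in the counterexample are the least possible.
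\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\phi:G\to T$ be a homomorphism from a reductive group to a torus over a field $K$. For a finite separable extension $L/K$, the norm principle is the inclusion $N_{L/K}(\phi(G(L)))\subseteq\phi(G(K))$. We work with its cohomological variant, which is due to Gille. The two variants are compared in \cite[Section~2]{So}.

\begin{defi}\textbf{(Norm Principle)}
Let $G$ be a semisimple $K$-group with center $Z$. The norm principle holds for $G$ over $L/K$ if
$$\cores_{L/K}\big(\Ker[H^1(L,Z)\to H^1(L,G)]\big)\subseteq \Ker[H^1(K,Z)\to H^1(K,G)].$$
It holds for $G$ if it holds over every finite separable extension $L/K$.
\end{defi}

Barquero and Merkurjev \cite[Theorem~1.1]{BM} proved the norm principle for groups with no component of type $D_n$ $(n\geq 4)$, $E_6$ or $E_7$. Among the classical groups this leaves $Spin(A,\sigma)$, where $A$ is a central simple algebra of degree $2n\geq 8$ and $\sigma$ is an orthogonal involution. For these groups the principle holds over number fields by work of Gille \cite{Gi}, and Bhaskhar \cite{Bh} showed that in general the obstruction is a scalar, defined modulo spinor norms. Recently Scavia \cite{Sc} proved the principle over every field of characteristic not $2$ when $A$ is split.

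With the completions of function fields of curves over number fields in mind, Soofiani \cite[Section~1]{So} asked whether ``Hensel's lemma'' holds for the norm principle.

\medskip
\underline{Question:} Let $K$ be a complete discretely valued field whose residue field $k$ has characteristic not $2$. Suppose that all groups $Spin(A,\sigma)$ over all finite extensions of $k$ satisfy the norm principle. Do all groups $Spin(A,\sigma)$ over $K$ satisfy it?
\medskip

The analogous statement for split algebras is due to Bhaskhar, Chernousov and Merkurjev \cite[Theorem~5.1]{BCM}. The main theorem of \cite{So} concerns index $2$.

\begin{thm}\label{old}\cite[Theorem~1.5]{So}
Let $K$ and $k$ be as above. If the norm principle holds for the spinor groups of all regular skew-hermitian forms over quaternion algebras over finite extensions of $k$, then it holds for the spinor groups of all such forms over $K$.
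\end{thm}

In this paper we treat algebras of arbitrary index. Our main theorem answers the Question in the negative, in the first index not covered by Theorem \ref{old}.

\begin{thm}\label{main}
There is a complex algebraic surface $S$ such that the fields $k=\mathbb{C}(S)((t))$ and $K=k((\pi))$ have the following properties.
\begin{enumerate}
\item The norm principle holds for all groups $Spin(A,\sigma)$ over all finite extensions of $k$.
\item There are a central simple $K$-algebra $A$ of degree $8$ and index $4$, an orthogonal involution $\sigma$ on $A$, and an unramified quadratic extension $L/K$, such that the norm principle fails for $Spin(A,\sigma)$ over $L/K$.
\end{enumerate}
\end{thm}

For the residue fields which motivated the Question, the answer is affirmative in every index.

\begin{thm}\label{positive}
Let $K$ be a complete discretely valued field whose residue field $k$ has characteristic not $2$. Let $(A,\sigma)$ be a central simple $K$-algebra of degree $2n\geq4$ with orthogonal involution. The norm principle holds for $Spin(A,\sigma)$ in each of the following cases:
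\begin{enumerate}
\item[(a)] $k$ is a number field;
\item[(b)] $cd_2(k)\leq 2$;
\item[(c)] every quadratic form of dimension $2n$ over a finite extension of $k$ is isotropic.
\end{enumerate}
\end{thm}

Case (a) covers the completion of the function field of a curve over a number field at any closed point. Case (b) includes $p$-adic fields and global fields of odd characteristic as residue fields. For these fields, Theorem \ref{old} applies only when the index of $A$ is at most $2$.

The residue field in Theorem \ref{main} has $cd_2(k)=3$, which is minimal by case (b). The degree $8$ is minimal by \cite{BM}. In fact, by \cite{BM} and case (c), it is the only degree in which the norm principle fails over that field $K$. We do not decide whether the hypothesis on $k$ can be removed from Theorem \ref{old}.

Both proofs rest on an explicit formula for the obstruction. If $L/K$ is quadratic and $g$ is a proper similitude over $L$ with conjugate $\bar g$, then the obstruction attached to $g$ is $\Nrd(g+\bar g)$. For the counterexample we use a generic orthogonal sum of two involutions of degree $4$. Such sums were used to study improper similitudes by Qu\'eguiner-Mathieu and Tignol \cite{QT}.

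The paper has seven sections. Section \ref{s:known} collects known facts on spinor norms and multipliers. In Section \ref{s:obs} we recall the reduction to quadratic extensions and prove the formula. In Section \ref{s:unit} we show that over a complete discretely valued field the obstruction is always represented by a unit, and in Section \ref{s:pos} we deduce Theorem \ref{positive}. Section \ref{s:tech} contains a lemma on norms from cyclic quartic extensions, which is used in Section \ref{s:main} to prove Theorem \ref{main}.

\section{Spinor norms and the classical norm principles}\label{s:known}

From now on the fields over which our groups are defined are infinite and of characteristic not $2$. Let $(A,\sigma)$ be a central simple $K$-algebra of degree $2n\geq 4$ with orthogonal involution, and let $Z$ be the center of $Spin(A,\sigma)$. A similitude $g$ with multiplier $\lambda=\sigma(g)g$ is \emph{proper} if $\Nrd(g)=\lambda^n$, and \emph{improper} if $\Nrd(g)=-\lambda^n$. We write $O^+$, $GO^+$ and $PGO^+$ for the groups of proper isometries, proper similitudes and proper projective similitudes of $(A,\sigma)$.

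The map $GO^+(K)\to PGO^+(K)$ is surjective. Hence the isogeny $Spin(A,\sigma)\to PGO^+$ gives a homomorphism $\delta:GO^+(K)\to H^1(K,Z)$ with image
$$I(K):=\Ker[H^1(K,Z)\to H^1(K,Spin(A,\sigma))].$$
The norm principle over $L/K$ says that $\cores_{L/K}\delta(g)\in I(K)$ for all $g\in GO^+(L)$. The sequence $1\to\mu_2\to Z\to\mu_2\to1$ yields an exact sequence
\begin{equation}\label{seq}
K^*/K^{*2}\overset{\iota}{\longrightarrow}H^1(K,Z)\longrightarrow K^*/K^{*2},
\end{equation}
whose second map sends $\delta(g)$ to the multiplier of $g$. For $\rho\in O^+(K)$ we have $\delta(\rho)=\iota(\sn\rho)$, where $\sn$ is the spinor norm. The group of spinor norms is
$$\Sn(A,\sigma)=\{c\in K^*\mid \iota(c)\in I(K)\}.$$
If $\sigma$ is adjoint to a quadratic form $q$, this is the group $\Sn(q)$ generated by the products of two nonzero values of $q$. In particular, for a regular form $q$,
\begin{equation}\label{iso}
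c\in \Sn(q)\quad\text{whenever } q\perp -cq \text{ is isotropic.}
\end{equation}

\begin{thm}\label{gille}\textbf{(Gille, Merkurjev)}
Let $L/K$ be a finite separable extension.
\begin{enumerate}
\item If $g\in GO^+(L)$ is $R$-equivalent to $1$, then $\cores_{L/K}\delta(g)\in I(K)$.
\item $N_{L/K}(\Sn(A_L,\sigma))\subseteq \Sn(A,\sigma)$.
\end{enumerate}
\end{thm}
\begin{proof}
Both parts follow from \cite[Th\'eor\`eme~A]{Gi}, the second because $O^+$ is rational. See also \cite{Me} and \cite[Section~3.1]{So}.
\end{proof}

\begin{thm}\label{scharlau}
\leavevmode
\begin{enumerate}
\item A multiplier $\lambda$ of $(A,\sigma)$ is the multiplier of a proper similitude if and only if $(\disc\sigma,\lambda)=0$ in $Br(K)$.
\item For $L/K$ finite and separable, the norm of the multiplier of an element of $GO^+(L)$ is the multiplier of an element of $GO^+(K)$.
\end{enumerate}
\end{thm}
\begin{proof}
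By \cite[(13.38)]{KMRT}, the class $(\disc\sigma,\lambda)$ is $0$ for a proper similitude and $[A]$ for an improper one. Improper isometries exist when $A$ is split, so (1) follows. Norms of multipliers are multipliers by Scharlau's norm principle \cite[(12.21)]{KMRT}. Now (2) follows from (1) and the projection formula.
\end{proof}

\begin{lem}\label{zass}\textbf{(Zassenhaus)}
If $\rho\in O^+(K)$ and $1+\rho$ is invertible, then $\sn\rho=\Nrd(1+\rho)K^{*2}$.
\end{lem}
\begin{proof}
For split $A$ this is proved in \cite{Za}. The general case follows, since $K$ is algebraically closed in the function field of the Severi--Brauer variety of $A$.
\end{proof}

\section{Reduction to quadratic extensions, and a formula for the obstruction}\label{s:obs}

\subsection{Reduction to quadratic extensions}
The following argument is that of \cite[Theorem~2.7]{BCM} and \cite[Theorem~4.3]{So}. We include it because we need the version with finite base extensions.

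\begin{lem}\label{quad}
Suppose that the norm principle holds for $Spin(A,\sigma)$ over every quadratic extension $F'/F$ with $F/K$ finite and separable. Then it holds for $Spin(A,\sigma)$.
\end{lem}
\begin{proof}
Let $L/K$ be finite and separable, $g\in GO^+(L)$, and $v=\cores_{L/K}\delta(g)$. By Theorem \ref{scharlau} and \eqref{seq}, $v\in\iota(c)I(K)$ for some $c\in K^*$. In a Galois closure of $L/K$, let $K'$ be the fixed field of a Sylow $2$-subgroup. Each factor of $L\otimes_KK'$ is reached from $K'$ by a tower of quadratic extensions. Hence $v_{K'}\in I(K')$, that is, $c\in\Sn(A_{K'},\sigma)$. Since $[K':K]$ is odd, Theorem \ref{gille}(2) gives $c\in\Sn(A,\sigma)$.
\end{proof}

\subsection{The formula}
Let $L/K$ be a quadratic field extension, and denote the conjugation of $A_L$ over $A$ by $x\mapsto\bar x$. For $g\in GO^+(L)$, the function $z\mapsto\Nrd(zg+\bar z\bar g)$ is a nonzero polynomial on the $K$-vector space $L$, since the coefficient of $z^{2n}$ is $\Nrd(g)$. So after multiplying $g$ by a scalar, which does not change $\delta(g)$, we may assume that $g+\bar g$ is invertible.

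\begin{thm}\label{formula}
Let $g\in GO^+(L)$ be such that $s:=g+\bar g$ is invertible. Then $\gamma:=g\,\sigma(s)\,\bar g\,s^{-1}$ lies in $GO^+(K)$, and
$$\cores_{L/K}\delta(g)=\delta(\gamma)\cdot\iota(\Nrd s).$$
In particular, $\cores_{L/K}\delta(g)\in I(K)$ if and only if $\Nrd(g+\bar g)\in\Sn(A,\sigma)$.
\end{thm}
\begin{proof}
Let $\lambda$ be the multiplier of $g$. The element $r:=g\sigma(s)\bar g=\lambda\bar g+\bar\lambda g$ lies in $A$, and
$$\sigma(r)r=\lambda\bar\lambda\,\big(\lambda+\bar\lambda+\sigma(g)\bar g+\sigma(\bar g)g\big)=\lambda\bar\lambda\,\sigma(s)s.$$
So $\gamma=rs^{-1}$ is a similitude over $K$ with multiplier $\lambda\bar\lambda$. It is proper because $\Nrd\gamma=(\lambda\bar\lambda)^n$.

Let $U\subseteq R_{L/K}(GO^+_L)$ be the open subvariety where $s$ is invertible. It is smooth and geometrically integral, and it contains $1$. Applied to the universal point, the expression
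$$\xi=\cores_{L/K}\delta(g)\cdot\delta(\gamma)^{-1}\cdot\iota(\Nrd s)$$
defines a class in $H^1_{\text{\'et}}(U,Z)$. Here $\delta$ is the pullback of the $Z$-torsor $Spin(A,\sigma)\to PGO^+$. It suffices to show that $\xi$ is trivial. Its value at $1\in U(K)$ is trivial, and the kernel of $H^1(U,Z)\to H^1(U_{K^{sep}},Z)$ is $H^1(K,Z)$. As $U$ is normal and $Z$ is finite \'etale, it is therefore enough to show that $\xi$ is trivial over the field $\Omega=K^{sep}(U)$.

Over $\Omega$ the algebra $A$ is split, the pair $(g,\bar g)$ becomes the generic point $(g,g')$ of $GO^+\times GO^+$, and the corestriction becomes $\delta(g)\delta(g')$. Let $\lambda'$ be the multiplier of $g'$, and put $x=gg'^{-1}$. Then
$$s=(1+x)g',\qquad \gamma=\lambda'x\cdot\sigma(1+x)(1+x)^{-1},\qquad \lambda'g'^{-2}=\sigma(g')g'^{-1}.$$

Let $y$ be either $1+x$ or $g'$. It commutes with $\sigma(y)$, so $\sigma(y)y^{-1}$ is a proper isometry. The eigenvalues of a generic proper similitude with multiplier $\mu$ form $n$ pairs $\{e,\mu/e\}$. Hence the characteristic polynomial of $y+\sigma(y)$ is the square of a monic polynomial, which has coefficients in $\Omega$ because the characteristic is not $2$. So $\det(y+\sigma(y))$ is a square. It is nonzero, as one sees by setting $g=g'=1$. By Lemma \ref{zass}, the spinor norm of $\sigma(y)y^{-1}$ is $\det y$. Therefore $\delta(g')^{-2}=\iota(\det g')$, and
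$$\delta(\gamma)=\delta(g)\delta(g')^{-1}\iota(\det(1+x))=\delta(g)\delta(g')\iota(\det s).$$
Thus $\xi$ is trivial over $\Omega$.
\end{proof}

\begin{cor}\label{u8}
Suppose that every quadratic form of dimension $9$ over a finite extension of $K$ is isotropic. Then the norm principle holds for all groups $Spin(A,\sigma)$ over $K$.
\end{cor}
\begin{proof}
By \cite{BM} we may assume $n\geq3$. The hypothesis passes to finite extensions. By Lemma \ref{quad} and Theorem \ref{formula}, it thus suffices to prove $\Nrd(A^*)\subseteq\Sn(A,\sigma)$. A reduced norm is a norm from a finite separable splitting field $E$ of $A$, and $\Sn(A_E,\sigma)=E^*$ by \eqref{iso}. Now apply Theorem \ref{gille}(2).
\end{proof}

\section{Reduction to a unit obstruction}\label{s:unit}

In this section and the next, $K$ is a complete discretely valued field with residue field $k$ of characteristic not $2$, and $L/K$ is a quadratic field extension. Let $D$ be the division algebra Brauer equivalent to $A$. Its degree is a power of $2$. We normalize the valuation of $D$ to have value group $\mathbb{Z}$. Residues of units are denoted by a tilde, and $\langle\!\langle a,b\rangle\!\rangle=\langle1,-a\rangle\otimes\langle1,-b\rangle$.

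\begin{lem}\label{unif}
If $D\neq K$, then either $D$ has a uniformizer whose reduced norm is a square, or $D$ is a ramified quaternion algebra.
\end{lem}
\begin{proof}
Choose a symplectic involution $\theta$ on $D$. It preserves the valuation. Reduced norms of $\theta$-symmetric elements are squares \cite[(2.9)]{KMRT}, so we are done if $x+\theta(x)$ is a uniformizer for some uniformizer $x$. Otherwise $\theta(x)\equiv-x$, modulo terms of higher valuation, for every uniformizer $x$. Applying this to $x$ and $ux$, where $u$ is a unit, we get $\theta(u)\equiv x^{-1}ux$.

So conjugation by $x$ induces on the residue algebra $\widetilde D$ an automorphism of order at most $2$ which is also an anti-automorphism. Hence $\widetilde D$ is a field. It is separable over $k$, its degree being a power of $2$. By \cite[Proposition~1.7]{JW} it is Galois over $k$, with group generated by this automorphism. Thus $[\widetilde D:k]\leq2$. The ramification index $e$ of $D$ satisfies $e\leq\deg D$ and $e[\widetilde D:k]=(\deg D)^2$. It follows that $e=\deg D=2$.
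\end{proof}

If $D$ is a quaternion algebra, then $\sigma$ is adjoint to a skew-hermitian form $h=\langle p_1,\dots,p_n\rangle$, with $p_r$ pure quaternions. The field $K(p_r)$ splits $A$ and makes $\sigma$ isotropic. By \eqref{iso} and Theorem \ref{gille}(2),
\begin{equation}\label{line}
N_{K(p_r)/K}(K(p_r)^*)\subseteq\Sn(A,\sigma).
\end{equation}

\begin{lem}\label{special}
Let $D=(a,\pi)$, with standard generators $i,j$, where $i^2=a$ is a nonsquare unit and $j^2=\pi$ is a uniformizer. Suppose that $\sigma$ is adjoint to $h=\varphi\otimes\langle i\rangle$, where $\varphi$ is a diagonal quadratic form with unit entries. Then the norm principle holds for $Spin(A,\sigma)$ over $L/K$.
\end{lem}
\begin{proof}
Let $g\in GO^+(L)$ have multiplier $\lambda$. By Theorem \ref{gille}(2), the class $o(\lambda)$ of $\cores_{L/K}\delta(g)$ in $H^1(K,Z)/I(K)$ depends only on $\lambda L^{*2}$, and it is multiplicative in $\lambda$. It is trivial in each of the following situations.
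\begin{enumerate}
\item[(i)] $g\in GO^+(K)$. Then the corestriction is $\delta(g)^2$.
\item[(ii)] $\sigma_L$ is hyperbolic. Then $A_L$ has an idempotent $e$ with $\sigma(e)=1-e$. We can take $g=\lambda e+\sigma(e)$, which is $R$-equivalent to $1$.
\item[(iii)] $g+\bar g\in GL_n(K(i))$. Then $\Nrd(g+\bar g)$ is a norm from $K(i)$, and we use \eqref{line} and Theorem \ref{formula}.
\end{enumerate}

We have $\disc\sigma=a^n$, so $(a^n,\lambda)=0$ over $L$. Over a splitting field of $D$, the involution $\sigma$ is adjoint to $\psi=\varphi\otimes\langle1,-a\rangle$. Hence $\langle1,-\lambda\rangle\psi$ is hyperbolic over the function field of the conic of $D_L$. By \cite[Chapter~X, \S4]{Lam},
\begin{equation}\label{witt}
\langle1,-\lambda\rangle\,\psi\in\langle\!\langle a,\pi\rangle\!\rangle W(L).
\end{equation}

\textbf{Case 1: $L/K$ is unramified.} If $a$ is a square in $L$, then (ii) applies, so assume it is not. If $\lambda$ has odd valuation, then $(a,\lambda)\neq0$ and so $n$ is even. In that case $\mathrm{diag}(j,\dots,j)$ is a proper similitude over $K$ with multiplier $\pi$. By (i) we may therefore assume that $\lambda$ is a unit.

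The two residue forms of an element of $\langle1,-\pi\rangle W(L)$ are opposite, and the left side of \eqref{witt} has second residue zero. By Springer's theorem, $\lambda\psi_L\cong\psi_L$. A hermitian form over $L(i)/L$ is determined by its trace form, so $\lambda$ is a multiplier of $\varphi$ viewed as such a hermitian form. We may thus take $g\in GL_n(L(i))$; this similitude of $h_L$ is proper, since $N_{L(i)/L}(\det g)=\lambda^n$. After multiplying $g$ by a scalar, (iii) applies.

\textbf{Case 2: $L/K$ is ramified.} Write $L=K(\sqrt{b\pi})$ with $b$ a unit, so that $\langle\!\langle a,\pi\rangle\!\rangle_L\cong\langle\!\langle a,b\rangle\!\rangle_L$. We use the fact that an orthogonal involution is hyperbolic if it becomes so over the function field of the Severi--Brauer variety \cite[Theorem~1.1]{Ka}. If $\lambda$ has odd valuation, then taking first residues in \eqref{witt} and lifting gives $\psi_L\in\langle\!\langle a,b\rangle\!\rangle W(L)$. So $\sigma_L$ is hyperbolic, and (ii) applies.

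Otherwise we may assume that $\lambda$ is a unit of $K$. Since $K$ and $L$ have the same residue field, we get $\langle1,-\lambda\rangle\psi\in\langle\!\langle a,b\rangle\!\rangle W(K)$ and $(a^n,\lambda)=0$ over $K$. Let $D'\cong(a,b)$ be the $K$-subalgebra of $D_L$ generated by $i$ and $j'=bj/\sqrt{b\pi}$. Let $h'$ be the form $\varphi\otimes\langle i\rangle$ over $D'$, so that $h'_L=h_L$. By the fact just quoted, $h'\perp-\lambda h'$ is hyperbolic. By Theorem \ref{scharlau}(1) we may take $g$ to be a proper similitude of $h'$.

Write $g=x+j'y$ with $x,y\in M_n(K(i))$. The condition $\det x\neq0$ defines an open subset of the rational $K$-variety $g\cdot O^+(h')$. This subset is nonempty, as it contains the geometric point $\sqrt\lambda$. So we may assume $\det x\neq0$. Conjugation of $D_L$ over $D$ fixes $i$ and sends $j'$ to $-j'$. Hence $g+\bar g=2x$, and (iii) applies.
\end{proof}

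\begin{thm}\label{unit}
For every $(A,\sigma)$ over $K$ and every $g\in GO^+(L)$, there is a unit $u$ of $D$ such that $\cores_{L/K}\delta(g)\in\iota(\Nrd_Du)\,I(K)$.
\end{thm}
\begin{proof}
If the norm principle holds over $L/K$, we can take $u=1$. This is so when $D=K$, by \cite[Theorem~1.1]{Sc}. In general, since $\Nrd(A^*)=\Nrd(D^*)$, Theorem \ref{formula} gives the assertion for some $u\in D^*$ which need not be a unit. Suppose that $D$ contains an element $x$ of odd valuation with $\Nrd_Dx\in\Sn(A,\sigma)$. Then we can make $u$ a unit by multiplying it by a power of $x$ and an even power of a uniformizer.

By Lemma \ref{unif} and \eqref{line}, the only remaining case is that $D=(a,\pi)$ is ramified and all $\Nrd(p_r)$ have even valuation. Then each $K(p_r)$ is unramified and splits $D$, so it is isomorphic to $K(i)$. By the Skolem--Noether theorem, $\langle p_r\rangle\cong\langle\alpha_ri\rangle$ with $\alpha_r\in K^*$. Since $\langle i\rangle\cong\langle-jij\rangle=\langle\pi i\rangle$, we may take the $\alpha_r$ to be units. Now Lemma \ref{special} applies.
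\end{proof}

\section{Proof of Theorem \ref{positive}}\label{s:pos}

By \cite{BM} we may assume $n\geq3$. The hypotheses pass to finite extensions of $K$, so by Lemma \ref{quad} it suffices to treat a quadratic extension $L/K$. Let $g\in GO^+(L)$, let $u$ be as in Theorem \ref{unit}, and put $c=\Nrd_Du$. We must show that $c\in\Sn(A,\sigma)$.

Let $E/K$ be a finite separable splitting field of $A$, with uniformizer $\pi_E$ and residue field $\widetilde E$. Then $\sigma_E$ is adjoint to a form $q=q_0\perp\pi_Eq_1$, where $q_0$ and $q_1$ have unit entries. After scaling, $\dim q_0\geq n$. Since units with residue $1$ are squares, a unit of $E$ lies in $\Sn(q)$ if its residue lies in $\Sn(\tilde q_0)\Sn(\tilde q_1)$. By Theorem \ref{gille}(2), it is enough to find $E$ such that
\begin{equation}\label{goal}
c \text{ is, up to a square, the norm of a unit of } E,\quad\text{and}\quad \Sn(\tilde q_0)\Sn(\tilde q_1)=\widetilde E^*.
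\end{equation}

\textbf{Cases (b) and (c).} Let $E$ be a maximal subfield of $D$ containing $u$, so that $c=N_{E/K}(u)$. In case (c), $\Sn(\tilde q_0)=\widetilde E^*$ by \eqref{iso}. In case (b), choose a ternary subform of $\tilde q_0$. Its spinor norms are the reduced norms of a quaternion algebra. All $3$-fold Pfister forms over $\widetilde E$ are hyperbolic, because $cd_2(\widetilde E)\leq2$. So again $\Sn(\tilde q_0)=\widetilde E^*$.

\textbf{Case (a).} Let $R$ be a real closure of $K$. The algebra $L\otimes_KR$ is $R\times R$ or an algebraically closed field, so $(\cores_{L/K}\delta(g))_R\in I(R)$. Thus $c$ is both a spinor norm and a reduced norm over $R$. Consequently,
\begin{equation}\label{real}
\text{if } c<0 \text{ in } R,\text{ then } A_R \text{ is split and } \sigma_R \text{ is adjoint to an indefinite form.}
\end{equation}

Write $[A]=[A_0]+(a,\pi)$, with $A_0$ unramified of exponent at most $2$, $a$ a unit and $\pi$ a uniformizer. Put $k'=k(\sqrt{\tilde a})$, and let $B\in Br(k')$ be the restriction of the residue class of $A_0$. As $c$ is a reduced norm, $(c)\cup[A]=0$ in $H^3(K,\mathbb{Z}/2)$. Taking the residue gives $(\tilde c,\tilde a)=0$. So $\tilde c=N_{k'/k}(y)$ for some $y\in k'^*$. If $k'\neq k$, we may multiply $y$ by an element of $k^*$, which changes its norm by a square. In all cases we can thus arrange that $y>0$ at every real place of $k'$ where $\tilde c>0$.

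At a finite place $v$ of $k'$, the element $y$ is the reduced norm of a noncentral element of the quaternion division algebra over $k'_v$. So some polynomial $X^2-TX+y$ is irreducible over $k'_v$. The same is true at a real place where $y>0$. By weak approximation, choose $T\in k'$ such that $X^2-TX+y$ is irreducible at all real places where $y>0$, at all finite places where $B$ is nonzero, and at one further finite place. Let $\widetilde E$ be the field $k'[X]/(X^2-TX+y)$.

At a real place of $k'$ where $y<0$ we have $\tilde c<0$, so $B$ vanishes there by \eqref{real}. Hence $\widetilde E$ splits $B$ locally everywhere, and therefore globally. The unramified extension $E/K$ with residue field $\widetilde E$ thus splits $A$. A lift of the class of $X$ is a unit whose norm is $c$ up to a square.

By construction, $\tilde c<0$ at every real place $w$ of $\widetilde E$. By \eqref{real}, $q$ is indefinite at both orderings of $E$ above $w$. These give opposite signs to $\pi_E$, so one of $\tilde q_0,\tilde q_1$ is indefinite at $w$. By weak approximation, that form has two values whose product is negative at $w$ and positive at the other real places. Moreover, $\Sn(\tilde q_0)$ contains all totally positive elements, by the Hasse--Schilling theorem applied to the even Clifford algebra of a ternary subform. This proves \eqref{goal}, and hence Theorem \ref{positive}. \qed

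\section{Notations and a technical lemma}\label{s:tech}

\subsection{Notations}
The following data are used in the rest of the paper.

\begin{itemize}
\item $\Gamma=\langle\alpha\rangle\times\langle\beta\rangle\times\langle\tau\rangle$, where $\alpha,\beta,\tau$ have orders $4,2,2$.
\item The subgroups
$$H_1=\langle\beta,\tau\rangle,\quad H_2=\langle\alpha^2\beta,\tau\rangle,\quad H_1'=\langle\beta,\alpha^2\tau\rangle,\quad H_2'=\langle\alpha^2\beta,\alpha^2\tau\rangle.$$
Each has cyclic quotient of order $4$ generated by $\alpha$, and lies in $H_0=\langle\alpha^2,\beta,\tau\rangle$.
\item $P$: the free abelian group, written multiplicatively, on the ten symbols $a_m,b_m$ $(m\in\mathbb{Z}/4)$ and $w_m$ $(m\in\mathbb{Z}/2)$, with the following action of $\Gamma$:
$$\begin{array}{c|ccc}
 & a_m & b_m & w_m\\ \hline
\alpha & a_{m+1} & b_{m+1} & w_m\\
\beta & a_m & b_{m+2} & w_m\\
\tau & a_{m+2} & b_{m+2} & w_{m+1}
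\end{array}$$
The stabilizers of $a_m$ and $b_m$ are $H_1'$ and $H_2'$.
\item $c_1=a_0a_1a_2a_3$ and $c_2=b_0b_1b_2b_3$.
\item $\Lambda$: the quotient of $P$ by the relation $c_1c_2w_0w_1=1$. It is free on the $a_m$, the $b_m$ and $w_0$.
\item $R$: an \emph{admissible} ring. By this we mean a factorial domain with an action of $\Gamma$ such that $R^*=C\times\Lambda$ as a $\Gamma$-module, where $H^1(H,C)=0$ for every subgroup $H\subseteq\Gamma$.
\item $M$: the field of fractions of $R$. The group $\Gamma$ acts faithfully on it.
\item $k_0=M^\Gamma$, $\ F=M^{H_0}$, $\ l=M^{\langle\alpha,\beta\rangle}$, and $E_r=M^{H_r}$ for $r=1,2$.
\item $N(x)=x\,\alpha(x)\,\alpha^2(x)\,\alpha^3(x)$. On $E_r$ this is the norm to $k_0$.
\end{itemize}

\subsection{The lemma}

\begin{lem}\label{tech}
We have $c_1c_2\notin k_0^{*2}\,N(E_1^*)\,N(E_2^*)$.
\end{lem}
\begin{proof}
Let $H\subseteq\Gamma$. By the sequence $0\to\mathbb{Z}\to P\to\Lambda\to0$ and Shapiro's lemma, $H^1(H,R^*)=H^1(H,\Lambda)$ is the group of characters of $H$ which vanish on the stabilizers in $H$ of the ten symbols. Each of the groups
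$$H_0=H_1'H_2',\qquad H_1=\langle\beta,\beta\tau\rangle,\qquad H_2=\langle\alpha^2\beta\tau,\alpha^2\beta\rangle$$
is generated by its intersections with $H_1'$ and $H_2'$. So $H^1(H,R^*)=0$ for these three groups, and every $H$-invariant divisor of $R$ is the divisor of an element of $M^H$. On the other hand, $H^1(\langle\tau\rangle,R^*)$ has order $2$. It is generated by $\varepsilon=a_0a_1b_0b_1w_0$, since $\varepsilon\,\tau(\varepsilon)$ generates the kernel of $P\to\Lambda$.

Put $\Sigma=C^\Gamma k_0^{*2}$, and suppose that
\begin{equation}\label{rel}
c_1c_2\in N(e_1)N(e_2)\,\Sigma\qquad\text{with } e_r\in E_r^*.
\end{equation}
We modify $e_1$ and $e_2$, preserving \eqref{rel}, until they are units. Let $\mathcal{O}$ be a $\Gamma$-orbit of prime divisors which meets the support of $\dv e_1$ or $\dv e_2$. Fix $\mathfrak{p}\in\mathcal{O}$, and let $H$ be its stabilizer. Let $\Delta_r$ be the sum of the primes in the $H_r$-orbit of $\mathfrak{p}$. The part of $\dv e_r$ supported on $\mathcal{O}$ is an integer combination of the divisors $\alpha^m\Delta_r$.

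If $H\not\subseteq H_r$, then $HH_r\supseteq H_0$. So each $\alpha^m\Delta_r$ is the divisor of an element $e\in F^*$, and $N(e)\in k_0^{*2}$. We can therefore remove $\mathcal{O}$ from $\dv e_r$.

If $H\subseteq H_r$, write $\Delta_r=\dv e$ with $e\in E_r^*$. Multiplying $e_r$ by powers of $e^2$ and of the elements $\alpha^m(e)/e$, we can make the part of $\dv e_r$ on $\mathcal{O}$ equal to $0$ or $\Delta_r$. Note that $N(e)$ has valuation $1$ at $\mathfrak{p}$.

By \eqref{rel}, the valuation of $N(e_1)N(e_2)$ at $\mathfrak{p}$ is even. So $\mathcal{O}$ now occurs in neither divisor or in both. In the second case $H\subseteq H_1\cap H_2=\langle\tau\rangle$, and to remove $\mathcal{O}$ it suffices to find $f_r\in E_r^*$ with $\dv f_r=\Delta_r$ and $N(f_1)/N(f_2)\in k_0^{*2}$. Choose $z\in M^*$ whose divisor is the sum of the primes in the $\langle\tau\rangle$-orbit of $\mathfrak{p}$. After multiplying $z$ by a unit, we have $\tau(z)=z$ or $\tau(z)=\varepsilon z$.

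If $\tau(z)=z$, take $f_1=z\,\beta(z)$ and $f_2=z\,\alpha^2\beta(z)$. They have the same norm. If $\tau(z)=\varepsilon z$, take
$$f_1=z\,\beta(z)\,a_0a_1w_0,\qquad f_2=z\,\alpha^2\beta(z)\,b_0b_1w_0.$$
These are fixed by $\beta$ and by $\alpha^2\beta$ respectively. From
$$\varepsilon\,\beta(\varepsilon)=(a_0a_1w_0)^2c_2,\qquad \varepsilon\,\alpha^2\beta(\varepsilon)=(b_0b_1w_0)^2c_1$$
we get $\tau(f_r)/f_r=c_1c_2w_0w_1=1$. So $f_r\in E_r^*$, and $N(f_1)/N(f_2)=(c_1/c_2)^2$.

These modifications do not affect the other orbits. After finitely many steps, $e_1$ and $e_2$ are units. The $\Lambda$-component of $e_r$ is fixed by $\tau$, so it lifts to a $\tau$-invariant element of $P$. Such an element is a product of powers of $a_ma_{m+2}$, $b_mb_{m+2}$ and $w_0w_1$, whose images under $N$ are $c_1^2$, $c_2^2$ and $(w_0w_1)^4$. Hence $N(e_r)\in\Sigma$, and \eqref{rel} gives $c_1c_2\in x^2C^\Gamma$ for some $x\in k_0^*$. Then $x$ is a unit of $R$, so $c_1c_2$ is a square in $\Lambda$. This is a contradiction.
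\end{proof}

\section{Proof of the main theorem}\label{s:main}

\subsection{Part 1: the fields}
We use the Lefschetz theorems of Ravindra and Srinivas.

\begin{thm}\label{RS}\cite[Theorem~1]{RS1}, \cite[Theorem~1]{RS2}
Let $X$ be a normal projective complex variety of dimension at least $3$, and let $\phi:X\to\mathbb{P}^N$ be a finite morphism. If $\dim X=3$, assume that $(\phi_*K_X)(1)$ is globally generated, where $K_X$ is the canonical sheaf. If $Y$ is the preimage of a very general hyperplane, then the restriction map $\Cl(X)\to\Cl(Y)$ is an isomorphism.
\end{thm}

\begin{lem}\label{surface}
There is an admissible ring which is a finitely generated $\mathbb{C}$-algebra of dimension $2$, with $\Gamma$ acting $\mathbb{C}$-linearly.
\end{lem}
\begin{proof}
Start with $R=\mathbb{C}[u_1^{\pm1},u_2^{\pm1},u_3^{\pm1}][\Lambda]$, where $\Gamma$ acts on the $u_i$ through three characters which generate its dual group. Let $C$ be the group of monomials in the $u_i$ with coefficients in $\mathbb{C}^*$. For $H\subseteq\Gamma$, the sequence $1\to\mathbb{C}^*\to C\to\mathbb{Z}^3\to0$ has surjective connecting map $\mathbb{Z}^3\to H^1(H,\mathbb{C}^*)$. So $H^1(H,C)=0$, and $R$ is admissible of dimension $12$.

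We show how to lower the dimension of such a ring $R$ by one, as long as it is at least $3$. Let $X$ be the normalization, in the fraction field of $R$, of a projective closure of $\Spec R^\Gamma$. It contains $\Spec R$ as an open subset and has a finite $\Gamma$-invariant morphism $\phi$ to a projective space. After composing $\phi$ with a Veronese embedding of high degree, Theorem \ref{RS} applies. The resulting subvariety $Y$ is $\Gamma$-stable. By Bertini's theorems it is normal and irreducible. Write $Y\cap\Spec R=\Spec R'$.

The complement of $\Spec R$ in $X$ is a union of prime divisors $X_1,\dots,X_s$, each of dimension at least $2$. By Bertini's theorems again, they restrict to distinct prime divisors of $Y$, whose union is the complement of $\Spec R'$. Restriction therefore maps the exact sequence
$$1\to R^*/\mathbb{C}^*\to\mathbb{Z}^s\to\Cl(X)\to\Cl(R)\to0$$
to the corresponding sequence for $R'$ and $Y$, and it is bijective on the two middle terms. So $\Cl(R')=0$, and $R^*\to R'^*$ is an isomorphism of $\Gamma$-modules. Thus $R'$ is admissible.
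\end{proof}

Fix $R$ as in Lemma \ref{surface}, and let $S=\Spec R^\Gamma$, so that $k_0=\mathbb{C}(S)$. Put
$$k=k_0((t)),\qquad K=k((\pi)),\qquad L=l\otimes_{k_0}K.$$
Quadratic forms of dimension $5$ over finite extensions of $k_0$ are isotropic, by the Tsen--Lang theorem. By Springer's theorem, forms of dimension $9$ over finite extensions of $k$ are isotropic. Corollary \ref{u8} now gives assertion (1) of Theorem \ref{main}.

\subsection{Part 2: the algebra with involution}
Put $x_1=a_0$ and $x_2=b_0$. For $r=1,2$, the element $x_r$ is fixed by $H_r'$. So it lies in $E_rl$, and $\tau(x_r)=\alpha^2(x_r)$. Put $y_r=x_r\alpha^2(x_r)\in F^*$, so that $c_r=y_r\alpha(y_r)$. Consider the cyclic $k$-algebra
$$D_r=\bigoplus_{m=0}^{3}E_r((t))\,z_r^m,\qquad z_re=\alpha(e)z_r,\qquad z_r^4=t^2c_r.$$
Define
$$\sigma_r(e)=\alpha^2(e)\quad(e\in E_r((t))),\qquad \sigma_r(z_r)=ty_rz_r^{-1}.$$
Since $(ty_rz_r^{-1})^4=t^4c_r^2z_r^{-4}=t^2c_r$, these formulas extend to a $k$-linear involution of $D_r$. The element $j_r=z_r^2/t$ satisfies $j_r^2=c_r$, and $\sigma_r(ej_r)=ej_r$ for all $e\in E_r((t))$. The summands with $m=1$ and $m=3$ are interchanged by $\sigma_r$. So the symmetric elements form a space of dimension $2+4+4=10$, and $\sigma_r$ is orthogonal. Let $B_r=E_r\oplus E_rj_r$. This is a quaternion algebra over $F$.

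\begin{lem}\label{algebra}
The algebras $B_r$ and $D_r$ are division algebras, and $D_1\cong D_2$.
\end{lem}
\begin{proof}
Let $\chi_r:\Gamma\to\mathbb{Q}/\mathbb{Z}$ be the character with kernel $H_r$ and $\chi_r(\alpha)=1/4$, and let $\chi$ be the character of $l/k_0$. Then $2\chi_1=2\chi_2$ is the character of $F/k_0$, and $\chi_r+\chi$ has kernel $H_r'$. Since $c_r$ is the norm of $x_r\in M^{H_r'}$, we have $(\chi_r,c_r)=(\chi,c_r)$ in $Br(k_0)$. Since $c_1c_2=N_{l/k_0}(w_0^{-1})$, this class does not depend on $r$. Neither does $[D_r]=(2\chi_r,t)+(\chi_r,c_r)$, so $D_1\cong D_2$.

The class of $B_r$ is the restriction of $(\chi_r,c_r)$ to $F$. If one $B_r$ were split, both would be. We would then have $(\chi_r,c_r)=(2\chi_r,d_r)=(\chi_r,d_r^2)$ with $d_r\in k_0^*$, and so $c_r\in k_0^{*2}N(E_r^*)$ for $r=1,2$. This contradicts Lemma \ref{tech}. Finally, $z_r$ normalizes $B_r$ and $t=j_r^{-1}z_r^2$. So $D_r$ is the ring of skew Laurent series in $z_r$ over $B_r$, and it is a division algebra.
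\end{proof}

Identify $D_1$ and $D_2$ with one algebra $D$. As both involutions are orthogonal, there is $p\in D^*$ with $\sigma_1(p)=p$ and $\sigma_2(x)=p^{-1}\sigma_1(x)p$ for all $x$ \cite[(2.7)]{KMRT}. Let
$$A=M_2(D_K),$$
and let $\sigma$ be the involution adjoint to the hermitian form $\langle1,\pi p\rangle$ over $(D_K,\sigma_1)$. Then $A$ has degree $8$ and index $4$. The involution $\sigma$ is orthogonal, and it acts on diagonal matrices by $\sigma_1\times\sigma_2$.

\begin{lem}\label{spinor}
We have $\Sn(A,\sigma)\subseteq K^{*2}\,N(E_1^*)\,N(E_2^*)$.
\end{lem}
\begin{proof}
Let $\rho=(\rho_{ij})\in O^+(K)$. In the division algebra $D_K=D((\pi))$ we have
$$\sigma_1(\rho_{11})\rho_{11}+\pi\,\sigma_1(\rho_{21})p\rho_{21}=1,\qquad
\sigma_1(\rho_{12})\rho_{12}+\pi\,\sigma_1(\rho_{22})p\rho_{22}=\pi p.$$
In each equation the two summands, when nonzero, have $\pi$-adic valuations of different parity. Hence $\rho\in M_2(D[[\pi]])$ and $\rho_{12}\equiv0\pmod\pi$. The reduction of $\rho$ is thus triangular, and its diagonal entries $v_r\in D$ satisfy $\sigma_r(v_r)v_r=1$.

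The involution $\sigma_r$ preserves $B_r$ and the $z_r$-adic valuation. So $v_r$ is a power series in $z_r$, and its constant term $e_r+e_r'j_r\in B_r$ satisfies
$$1=\sigma_r(e_r+e_r'j_r)(e_r+e_r'j_r)=N_{E_r/F}(e_r)+c_rN_{E_r/F}(e_r')+2\alpha^2(e_r)e_r'j_r.$$
If $e_r=0$, then $c_r$ is a norm from $E_r/F$, which is impossible because $B_r$ is a division algebra. Hence $e_r'=0$ and $N_{E_r/F}(e_r)=1$.

Put $\rho_0=\mathrm{diag}(e_1,e_2)\in O^+(K)$. The element $\Nrd((1+\rho_0^{-1}\rho)/2)$ lies in $k[[\pi]]$, and its reduction
$$\prod_{r=1}^2\Nrd_D\big((1+e_r^{-1}v_r)/2\big)$$
lies in $1+tk_0[[t]]$. It is therefore a square in $K^*$, and Lemma \ref{zass} gives $\sn\rho=\sn\rho_0$. If neither $e_r$ equals $-1$, the same lemma gives $\sn\rho_0=N(1+e_1)N(1+e_2)K^{*2}$. In general $\rho_0$ is a product of two diagonal matrices of this kind.
\end{proof}

\subsection{Part 3: the similitude}
The algebra $D_r\otimes_{k_0}l$ contains $E_r\otimes_{k_0}l=E_rl$. On this field $\sigma_r$ acts as $\alpha^2$, and the conjugation of $l/k_0$ acts as $\tau$. Put $g_r=z_rx_r^{-1}$. Since $\sigma_r(z_r)z_r=ty_r$ and $\Nrd(z_r)=-t^2c_r$, we have
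$$\sigma_r(g_r)g_r=\frac{ty_r}{x_r\alpha^2(x_r)}=t,\qquad \Nrd(g_r)=\frac{-t^2c_r}{N(x_r)}=-t^2.$$
So $g=\mathrm{diag}(g_1,g_2)\in A_L$ is a similitude with multiplier $t$ and reduced norm $t^4$. In other words, $g\in GO^+(L)$. Moreover,
$$g_r+\bar g_r=z_r\cdot\frac{x_r+\alpha^2(x_r)}{y_r}.$$
The second factor lies in $F$. It is nonzero, since $x_r/\alpha^2(x_r)$ has infinite order in $\Lambda$. Its reduced norm is therefore a square, and
$$\Nrd(g+\bar g)\equiv(-t^2c_1)(-t^2c_2)\equiv c_1c_2 \pmod{K^{*2}}.$$
We have $k_0^*\cap K^{*2}=k_0^{*2}$. By Lemmas \ref{tech} and \ref{spinor}, $c_1c_2\notin\Sn(A,\sigma)$. By Theorem \ref{formula}, $\cores_{L/K}\delta(g)\notin I(K)$. This proves assertion (2), and completes the proof of Theorem \ref{main}. \qed

\begin{rema}
Theorem \ref{RS} serves only to make $k_0$ the function field of a surface. For a negative answer to the Question it is enough that the conclusion of Lemma \ref{tech} holds, and that forms of dimension $5$ over finite extensions of $k_0$ are isotropic. This can be arranged directly, by the argument behind the elementary obstruction of Colliot-Th\'el\`ene and Sansuc \cite{CTS}.

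Start from the admissible ring of dimension $12$. Given a regular form $q$ of dimension $5$ over a finite extension $k'/k_0$, let $W$ be the Weil restriction to $k_0$ of the affine cone $q=0$. Then $q$ is isotropic over $k'(W)$. Over an algebraic closure, the coordinate ring of $W$ is factorial and has only constant units. By Hilbert's Theorem 90 the same holds over $M$. So $M(W)^*/M^*$ is a permutation module, and Hilbert's Theorem 90 gives a $\Gamma$-equivariant retraction $M(W)^*\to M^*$. Hence the conclusion of Lemma \ref{tech} persists over $k_0(W)$. Doing this for all pairs $(k',q)$, repeating countably often, and taking the union gives the required field.
\end{rema}

\begin{rema}
The similitude $g$ is proper, but it is improper on each of the two residue involutions. Its multiplier is not the multiplier of a proper similitude of either of them over $L$. The passage to residue forms in \cite{BCM} and \cite[Lemma~8.2]{So} requires a similitude which is proper on both. For quadratic forms this is achieved with reflections, but a nonsplit algebra has no improper isometries. For this reason we have not used Theorem \ref{old} in the proof of Theorem \ref{positive}, even for quaternion algebras.
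\end{rema}

\end{document}
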